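\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title[Partial regularity for the Blake--Zisserman energy]{Partial regularity for the cracks and creases minimizing the Blake--Zisserman energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singular set of a minimizer of the Blake--Zisserman functional is essentially closed in every dimension, so that strong minimizers exist. When a crack costs less than two creases, we show that this set is a $\mathcal C^{1,\gamma}$ hypersurface outside a closed set of zero measure. No topological assumption is made.
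\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the weak plate model of Blake and Zisserman \cite{BZ}, a datum $g$ is approximated by a function $u$ that can break in two ways. It may jump across a \emph{crack} $K_0$. It may also fold along a \emph{crease} $K_1$, where $u$ is continuous and $\nabla u$ jumps. On a bounded open set $\Omega\subset\R^n$ the energy is
$$\F(u):=\int_\Omega\big(|\nabla^2u|^2+|u-g|^2\big)\,dx+\alpha\HH^{n-1}(K_0)+\beta\HH^{n-1}(K_1),$$
where $0<\beta\le\alpha\le2\beta$. This is the second order counterpart of the Mumford--Shah functional.

Carriero, Leaci and Tomarelli \cite{CLT1} proved that $\F$ has a minimizer in a class of weakly differentiable functions, recalled in Section~\ref{sec2}. For $n=2$ they showed that the singular set $K:=K_0\cup K_1$ is essentially closed \cite{CLT2}, and they derived Euler equations along portions of $K$ assumed to be smooth \cite{CLT3}; see also the survey \cite{CLT4}. To the best of our knowledge, two basic questions have remained open. One is whether $K$ is essentially closed for $n\ge3$. The other is whether $K$ is smooth anywhere, even for $n=2$.

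Our main result addresses both.

\begin{theorem}\label{main}
Let $n\ge2$, $0<\beta\le\alpha\le2\beta$ and $g\in L^\infty(\Omega)$. Let $u$ be a local minimizer of $\F$, and let $\K$ be the closure of $K$ in $\Omega$.
\begin{enumerate}
\item[(i)] We have $\HH^{n-1}(\K\setminus K)=0$ and $u\in\mathcal C^3(\Omega\setminus\K)$.
\item[(ii)] If $\alpha<2\beta$, there is a relatively closed set $\Sigma\subset\K$ with $\HH^{n-1}(\Sigma)=0$ and the following property. Near each point of $\K\setminus\Sigma$, the set $\K$ is the graph of a $\mathcal C^{1,1/20}$ function, and $u$ is $\mathcal C^{1,1/2}$ up to $\K$ from either side. If also $\beta<\alpha$, this graph is a pure crack or a pure crease: either the traces of $u$ differ at all its points, or they agree at all its points and those of $\nabla u$ differ.
\item[(iii)] If $\alpha=2\beta$, the local description in {\rm(ii)} holds near $\HH^{n-1}$-a.e.\ point of $K_1$.
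\end{enumerate}
\end{theorem}

\subsection*{Comments about the main result}

First, statement (i) extends to this functional the theorem of De Giorgi, Carriero and Leaci \cite{DCL}, with no restriction on $n$. It implies that the strong formulation of the problem has a solution in every dimension (Corollary~\ref{strong}).

Second, statement (ii) is the analogue of the Mumford--Shah regularity theorems of David \cite{D} and of Ambrosio, Fusco and Pallara \cite[Chapter 8]{AFP}. It requires neither connectedness nor separation.

Third, the result has limits. The exponent $1/20$ is not meant to be optimal, and we do not study tips, junctions or the dimension of $\Sigma$. At the endpoint $\alpha=2\beta$ we prove nothing beyond (i) about the crack. There a crack costs exactly as much as two creases bounding a thin steep ramp, and our comparison does not distinguish the two.

\subsection*{Comments about the proof}

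Since $\nabla^2u$ is the symmetric gradient of $\nabla u$, the functional $\F$ resembles a Griffith fracture energy restricted to gradient fields. Our starting point is the work of Babadjian, Iurlano and Lemenant \cite{BIL} on planar Griffith cracks. They extend the displacement from each side of the crack, let the extension disagree with the minimizer on a small \emph{wall set}, and add this wall to the crack of the competitor. They obtain energy decay by blowing up to a problem with a flat free boundary. We use both ideas. For later developments in the Griffith setting see \cite{LL,FLS,LLN}.

Three obstacles are specific to the present problem.

\emph{(i) The wall must be negligible.} The argument of \cite{BIL} for strong convergence of the blow-ups uses the Airy function, and hence planarity and connectedness. We use walls instead, so they must be much smaller than the energy. If the part of $K$ off a Lipschitz graph has measure $b$, Lemma~\ref{ext} gives extensions whose wall has measure of order $b^{n/(n-1)}$. Their energy bound is independent of the wall.

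\emph{(ii) There are two surface tensions.} A crack cannot be detected by the level sets of $u$ alone, because $\nabla u$ is uncontrolled on small fragments. We use level sets of the pair $(u,\nabla u)$, and a calibration with three values which counts each edge of a steep ramp with weight $1/2$.

\emph{(iii) A crease cannot be moved freely.} A perturbation of $u$ turns it into a more expensive crack. We show that a crease stays very close to the hyperplane where the two affine approximations of $u$ agree, and we rebuild it as a level set of the difference of the extensions.

Several other ingredients are borrowed. Replacing a function with small jump set by a Sobolev function off a small set is in the spirit of \cite{CCI,CCS}. Whitney extensions built from interior averages go back to Jones \cite{J}, and are used for free discontinuities in \cite{LL}. Filling holes by the coarea formula is David's device \cite{D}. The Lipschitz approximation and its harmonic blow-up follow De Giorgi's method, with a maximal function argument as in \cite{DS}.

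\subsection*{Organization of the paper}
Section~\ref{sec2} describes the variational problem. Section~\ref{sec3} deduces Theorem~\ref{main} from two decay estimates and a flatness lemma. The extension lemma is proved in Section~\ref{sec4}, and the decay estimates in Sections~\ref{sec5} and~\ref{sec6}. The Appendix contains two auxiliary lemmas and the strong formulation.

\section{Statement of the problem}\label{sec2}

\subsection{Notation}
We write $\HH:=\HH^{n-1}$ and $x=(x',x_n)$. Balls centred at the origin are $B_r\subset\R^n$ and $B'_r\subset\R^{n-1}$, and $|\cdot|$ denotes Lebesgue measure in either space. We set
$$Q_s:=B'_s\times(-s,s),\qquad H^\pm:=\{\pm x_n>0\},$$
$$\Gamma(x,T):=\{y\in B(x,T):\ y_n-x_n>|y'-x'|\}.$$
We refer to \cite{AFP} for $SBV$ functions and sets of finite perimeter. Inclusions between rectifiable sets are understood up to $\HH$-null sets.

\subsection{Definition of the problem}
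A function belongs to $GSBV$ if all its truncations are in $SBV_{\rm loc}$. We denote by $S_v$ the set where $v$ has no approximate limit in $\overline\R$. Suppose that $w$ and the components of its approximate gradient are in $GSBV(U)$. We put
$$K_0(w):=S_w,\qquad K(w):=S_w\cup S_{\nabla w},\qquad K_1(w):=K(w)\setminus K_0(w),$$
$$\sigma_w:=\alpha\HH\llcorner K_0(w)+\beta\HH\llcorner K_1(w),\qquad \B(w;A):=\int_A\big(|\nabla^2w|^2+|w-g|^2\big)\,dx,$$
and $\F(w;A):=\B(w;A)+\sigma_w(A)$. The class $\A(U)$ consists of those $w$ with $\F(w;U)<\infty$. By \cite{CLT1}, $\F$ attains its minimum in $\A(\Omega)$. A \emph{local minimizer} is a function $u\in\A(\Omega)$ such that $\F(u;\Omega)\le\F(w;\Omega)$ whenever $w\in\A(\Omega)$ and $\{w\ne u\}\Subset\Omega$.

The following facts follow from \cite[Sections 3.9--3.11 and 4.5]{AFP}, applied to the truncated components of the \emph{jet} $Z:=(w,\nabla w)$.

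\medskip\noindent{\bf Structure.} The set $K(w)$ is countably rectifiable, with normal $\nu_K$. At $\HH$-a.e.\ point of $K(w)$, the jet has two distinct one-sided traces in $\overline\R^{n+1}$. Their first components differ exactly on $K_0(w)$. If $\Phi$ is Lipschitz and constant outside a compact set, then $\Phi(Z)\in SBV_{\rm loc}$, its jump set lies in $K(w)$, and
\begin{equation}\label{chain}
|\nabla\Phi(Z)|\le C_\Phi(1+|\nabla^2w|).
\end{equation}
If two functions agree on a set, so do their approximate first and second derivatives, a.e.\ on that set.

\medskip\noindent{\bf Slicing.} Almost every line with a given direction meets $K(w)$ in finitely many points. Between these points $w$ is of class $W^{2,1}$ and $\nabla w$ of class $W^{1,1}$ along the line, with derivatives given by $\nabla w$ and $\nabla^2w$. The restriction of $w$ is continuous at the points of $K_1(w)$.

\medskip\noindent{\bf Walls.} Let $u$ be a local minimizer in an open set containing $\overline Q_1$, and let $w\in\A(Q_1)$. For a.e.\ $s\in(0,1)$, replacing $u$ by $w$ in $Q_s$ creates singularities on $\partial Q_s$ only where $u\ne w$. Hence
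\begin{equation}\label{wall}
\F(u;Q_s)\le\F(w;Q_s)+\alpha\HH(\partial Q_s\cap\{u\ne w\}).
\end{equation}
For such $s$ we may also modify $w$ on a compact subset of $Q_s$. Good radii will be selected using
\begin{equation}\label{fubini}
\int_{s'}^s\HH(\partial Q_t\cap W)\,dt=|W\cap Q_s\setminus Q_{s'}|.
\end{equation}

\section{The main quantities and proof of the $\mathcal C^{1,\gamma}$ regularity}\label{sec3}

From now on $u$ is a fixed local minimizer, with jet $Z$ and singular sets $K_0,K_1,K$. We let $\K$ be the support of $\HH\llcorner K$ in $\Omega$. Corollary~\ref{closed} will show that this is the closure of $K$. All balls are compactly contained in $\Omega$ and have radius less than $1$.

\subsection{The normalized energy}
Set $\omega(x,r):=r^{1-n}\F(u;B(x,r))$. Replacing $u$ by $0$ in the ball gives
\begin{equation}\label{upper}
\omega(x,r)\le C(n,\alpha,\|g\|_\infty).
\end{equation}
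The first decay estimate is proved in Section~\ref{sec5}.

\begin{proposition}\label{dec1}
There is $C_*>0$ with the following property. For each $\theta\in(0,10^{-4})$ there is $\eps\in(0,1)$ such that
$$r^{1/10}\le\eps\,\omega(x,r)\le\eps^2\quad\Longrightarrow\quad\omega(x,\theta r)\le C_*\theta\,\omega(x,r).$$
\end{proposition}

We always iterate such estimates with $\theta$ so small that $C_*\theta\le\theta^{1/10}$.

\begin{lemma}\label{iter}
Let $\theta,\eps\in(0,1)$, and let $Y\ge0$ be such that $r^{n-1}Y(r)$ is nondecreasing on $(0,r_1]$. Suppose that $Y(\theta r)\le\theta^{1/10}Y(r)$ whenever $r^{1/10}\le\eps Y(r)\le\eps^2$. If $Y(r_1)\le\eps$ and $r_1^{1/10}\le\theta^n\eps^2$, then $Y(r)\le C(\theta)(r/r_1)^{1/10}$ on $(0,r_1]$.
\end{lemma}

\begin{proof}
Put $M(r):=\max\{Y(r),\theta^{-n}\eps^{-1}r^{1/10}\}$ and suppose $M(r)\le\eps$. If $\eps Y(r)\ge r^{1/10}$, the hypothesis applies. Otherwise $Y(\theta r)\le\theta^{1-n}\eps^{-1}r^{1/10}$. In both cases $M(\theta r)\le\theta^{1/10}M(r)$, and we conclude by induction.
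\end{proof}

\begin{corollary}\label{closed}
There are $\eps_0,r_0>0$ such that
\begin{equation}\label{lower}
\omega(x,r)\ge\eps_0\qquad\text{for }x\in\K,\ r\le r_0.
\end{equation}
Moreover $\K=\overline K\cap\Omega$, and Theorem~\ref{main}{\rm(i)} holds.
\end{corollary}

\begin{proof}
Suppose that $r$ and $\omega(x,r)$ are small. For $y\in B(x,r/2)$ we have $\omega(y,r/2)\le2^{n-1}\omega(x,r)$, so $\omega(y,t)\to0$ as $t\to0$ by Proposition~\ref{dec1} and Lemma~\ref{iter}. A rectifiable set has density one at almost all its points. Hence $\HH(K\cap B(x,r/2))=0$ and $x\notin\K$. This proves \eqref{lower}.

Outside $\K$ we have $u\in H^2_{\rm loc}$, by Lemma~\ref{ext} with $b=0$, and $\Delta^2u=g-u$. Bootstrapping gives $u\in W^{4,p}_{\rm loc}$ for all finite $p$. So $u$ is $\mathcal C^3$ there and $K\subset\K$.

By \eqref{lower} and \cite[Theorem 2.56]{AFP}, $\HH(A)\le C\F(u;A)$ for every Borel set $A\subset\K$. Thus $|\K|=0$, and then $\HH(\K\setminus K)\le C\F(u;\K\setminus K)=0$.
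\end{proof}

\subsection{The excess}
Fix two distinct reference jets $P^\pm=(P_0^\pm,P_1^\pm)\in\R\times\R^n$. We consider two cases, each with its surface tension $\kappa$.
\begin{itemize}
\item \emph{Crack case:} either $P_0^+\ne P_0^-$ and $\alpha<2\beta$, or $\alpha=\beta$. We set $\kappa:=\alpha$.
\item \emph{Crease case:} $P_0^+=P_0^-$ and $\beta<\alpha$. We set $\kappa:=\beta$.
\end{itemize}
Let $d:=\frac14|P_0^+-P_0^-|$ if this number is positive, and $d:=\frac14|P_1^+-P_1^-|$ otherwise. Put $d_r:=d(1-r^{1/4})$.

Let $I_r$ be the set of points of $K$ at which one trace of $Z$ lies in $B(P^+,d_r)$ and the other in $B(P^-,d_r)$. In the crease case we keep only the points of $K_1$. On $I_r$ we orient $\nu_K$ towards the side of $P^+$. In both cases $\sigma_u$ has density $\kappa$ on $I_r$. The set $I_r$ grows as $r$ decreases, which leaves room for the traces to drift from one scale to the next.

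For a unit vector $\nu$ define the measure
$$\mathsf s_{r,\nu}:=\HH\llcorner(K\setminus I_r)+\tfrac14|\nu_K-\nu|^2\,\HH\llcorner I_r ,$$
which is nondecreasing in $r$. The \emph{excess} is
$$X(x,r):=r^{1-n}\Big(\B(u;B(x,r))+\min_{|\nu|=1}\mathsf s_{r,\nu}(B(x,r))\Big),$$
and $\nu(x,r)$ denotes an optimal direction. Then
\begin{equation}\label{mono}
t^{n-1}X(y,t)\le r^{n-1}X(x,r)\qquad\text{if }B(y,t)\subset B(x,r).
\end{equation}
The next two statements are proved in Section~\ref{sec6}.

\begin{lemma}\label{flat}
Let $x_k\in\K$, $r_k\to0$, $X(x_k,r_k)\to0$ and $\nu(x_k,r_k)\to\nu$. Then $\HH\llcorner r_k^{-1}(K-x_k)$ converges weakly* in $B_1$ to $\HH\llcorner\nu^\perp$. Every limit in $B_1$ of points of $r_k^{-1}(\K-x_k)$ belongs to $\nu^\perp$.
\end{lemma}

\begin{proposition}\label{dec2}
There is $C_*>0$ with the following property. For each $\theta\in(0,10^{-4})$ there is $\eps\in(0,1)$ such that, for $x\in\K$,
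$$r^{1/10}\le\eps X(x,r)\le\eps^2\quad\Longrightarrow\quad X(x,\theta r)\le C_*\theta\,X(x,r).$$
\end{proposition}

\subsection{Initialization of the main quantities}

\begin{proposition}\label{init}
At $\HH$-a.e.\ $x_0\in K$ the two traces of $Z$ are finite. If they are taken as $P^\pm$ and one of the two cases occurs, then $X(x_0,r)\to0$ as $r\to0$.
\end{proposition}

\begin{proof}
Let $K$ have the approximate tangent plane $e_n^\perp$ at $x_0$. Then $\HH(K\cap\Gamma(x_0,T))=o(T^{n-1})$. For small $T$, Lemma~\ref{poinc} and \eqref{upper} give affine functions $\ell_T$ such that
$$|u-\ell_T|+T|\nabla u-\nabla\ell_T|\le CT^{3/2}$$
on all but a small fraction of $\Gamma(x_0,T)$. Comparing on $\Gamma(x_0,T/2)$, we see that the jets of $\ell_T$ and $\ell_{T/2}$ at $x_0$ differ by at most $CT^{1/2}$. This is summable over dyadic $T$, so the upper trace is finite. The same holds for the lower trace.

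Since $\B(u;K)=0$, we have $\B(u;B(x_0,r))=o(r^{n-1})$ for $\HH$-a.e.\ $x_0\in K$, by \cite[Theorem 2.56]{AFP}. Fix a Borel orientation of $K$. The normal, the two traces and $\chi_{K_0}$ are approximately continuous with respect to $\HH\llcorner K$ at almost every point. At such a point, \eqref{upper} gives $\mathsf s_{r,\nu_K(x_0)}(B(x_0,r))=o(r^{n-1})$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Statement (i) is Corollary~\ref{closed}. If $\alpha<2\beta$, Proposition~\ref{init} applies at a.e.\ point of $K$. If $\alpha=2\beta$, it applies at a.e.\ point of $K_1$. The local description in (ii) holds on a relatively open subset of $\K$, so it suffices to prove it near such a point $x_0$.

\medskip\noindent{\bf Step 1: Convergence of the normals.} By \eqref{mono}, Proposition~\ref{dec2} and Lemma~\ref{iter}, there is $r_1>0$ such that
\begin{equation}\label{power}
X(x,r)\le Cr^{1/10}\qquad\text{for }x\in\K\cap B(x_0,r_1),\ r\le r_1.
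\end{equation}
By Lemma~\ref{flat} we may reduce $r_1$ so that $\HH(K\cap B(x,r))\ge cr^{n-1}$ for these $x$ and $r$.

Consider two such balls $B(y,t)\subset B(x,r)$ with $t\ge r/4$. For small $r$, the set $I_r\cap B(y,t)\subset I_t$ has measure at least $c'r^{n-1}$. Integrating over it, we get from \eqref{power}
$$|\nu(x,r)-\nu(y,t)|\le Cr^{1/20}.$$
Hence $\nu(x,r)$ converges uniformly, as $r\to0$, to a $\frac1{20}$-H\"older function $\nu(x)$. By Lemma~\ref{flat},
\begin{equation}\label{tang}
|(y-x)\cdot\nu(x)|=o(|y-x|)
\end{equation}
uniformly for $x,y\in\K$ near $x_0$.

\medskip\noindent{\bf Step 2: $\K$ is a graph.} Assume $x_0=0$ and $\nu(x_0)=e_n$. By \eqref{tang}, for small $\varrho$ the set $\K\cap Q_\varrho$ is a $\frac12$-Lipschitz graph over a relatively closed set $S\subset B'_\varrho$ containing $0$.

Suppose that $y'\in B'_{\varrho/2}\setminus S$. Let $x\in\K\cap Q_\varrho$ lie above a point of $S$ nearest to $y'$. The limit of the blow-ups of $\HH\llcorner K$ at $x$ then vanishes on an open half-space with vertical boundary. By Lemma~\ref{flat} this limit is $\HH\llcorner\nu(x)^\perp$, and $\nu(x)^\perp$ is not vertical. This is a contradiction.

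So $S\supset B'_{\varrho/2}$. By \eqref{tang} the graph is differentiable with normal $\nu$, and it is therefore of class $\mathcal C^{1,1/20}$.

\medskip\noindent{\bf Step 3: The traces.} On each side of the graph $u$ is in $H^2$, and $\int_{B(y,t)}|\nabla^2u|^2\le Ct^{n-1}$ for all small balls, by \eqref{upper}. Morrey's theorem shows that $\nabla u$ is $\frac12$-H\"older up to the graph. The traces of $Z$ are thus continuous, and they equal $P^\pm$ at $x_0$.

If $P_0^+\ne P_0^-$, the traces of $u$ differ near $x_0$. In the crease case, the traces of $\nabla u$ differ near $x_0$. In that case $K_0\subset K\setminus I_r$, so \eqref{power} shows that $K_0$ has density zero at every point of $\K$ near $x_0$. Hence $K_0$ is negligible there, and the continuous traces of $u$ coincide. \qed

\section{The extension lemma}\label{sec4}

We call $D\subset\R^n$ a \emph{side} if $D=\R^n$, or if $D=\{\pm(x_n-f(x'))>0\}$ for a $1$-Lipschitz function $f$ with $|f|\le1/2$.

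\begin{lemma}\label{ext}
There are $b_0,C>0$, depending only on $n$, with the following property. Let $D$ be a side and $w\in\A(B_{200})$, and suppose that $b:=\HH(K(w)\cap D\cap B_{200})\le b_0$. Then there is $v\in H^2(B_2)$ such that
$$\int_{B_2}|\nabla^2v|^2\le C\int_{B_{200}}|\nabla^2w|^2,\qquad |\{v\ne w\}\cap D\cap B_2|\le Cb^{\frac n{n-1}}.$$
\end{lemma}

\begin{proof}
After a reflection, $\Gamma(x,T)\subset D$ for all $x\in D$ and $T>0$. We use Lemma~\ref{poinc} with a small dimensional $\eta$, fixed in Step 2, and the corresponding $\delta$. Let $\mathcal M$ be the Hardy--Littlewood maximal function of $|\nabla^2w|\chi_{B_{200}}$.

\medskip\noindent{\bf Step 1: The good set.} Let $A$ be the set of $x\in D\cap B_2$ such that
$$\HH(K(w)\cap D\cap B_{200}\cap B(x,t))\le\delta t^{n-1}\qquad\text{for all }t>0.$$
By Vitali's lemma, $D\cap B_2\setminus A$ is covered by balls of radii $5t_i$ with $\sum t_i^{n-1}\le b/\delta$. Hence
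$$|D\cap B_2\setminus A|\le C\sum t_i^n\le Cb^{\frac n{n-1}}.$$
In particular $|A|>0$ if $b_0$ is small.

\medskip\noindent{\bf Step 2: A Whitney construction.} For $\tau\in(0,1)$ and $x\in B_2$ set $h(x):={\rm dist}(x,A)+\tau\le5$. Choose a maximal family of points $x_i\in B_2$ such that the balls $B(x_i,h_i/30)$ are disjoint, where $h_i:=h(x_i)$. The balls $B(x_i,h_i/10)$ cover $B_2$, and the balls $B(x_i,h_i/5)$ have bounded overlap. Let $(\varphi_i)$ be a partition of unity on $B_2$ subordinate to the latter, with $|\nabla^m\varphi_i|\le Ch_i^{-m}$ for $m\le2$.

Pick $y_i\in A$ with $|y_i-x_i|\le h_i$. The cone $\Gamma_i:=\Gamma(y_i,25h_i)$ lies in $D\cap B_{200}$, and Lemma~\ref{poinc} gives an affine function $\ell_i$ associated with it. Set $v_\tau:=\sum_i\varphi_i\ell_i$.

Suppose that $x\in B_2$ lies in the supports of $\varphi_i$ and $\varphi_j$. Then $\frac23\le h_j/h_i\le\frac32$ and $|y_i-y_j|\le3h_i$. So $\Gamma_i\cap\Gamma_j$ contains the ball $B(y_i+10h_ie_n,h_i)$. If $\eta$ is small, both $\ell_i$ and $\ell_j$ are within $Ch_i^2\mathcal M(x)$ of $w$ on half of this ball. Since they are affine, $|\ell_i-\ell_j|\le Ch_i^2\mathcal M(x)$ on $B(x,h_i)$. Writing $v_\tau=\ell_i+\sum_j\varphi_j(\ell_j-\ell_i)$, we obtain
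$$|\nabla^2v_\tau|\le C\mathcal M\qquad\text{in }B_2.$$

\medskip\noindent{\bf Step 3: The limit $\tau\to0$.} Let $x\in A$ be a point of approximate continuity of $w$ with $\mathcal M(x)<\infty$. Then $h(x)=\tau$. Each $\ell_i$ with $\varphi_i(x)\neq0$ is within $o(1)$ of $w(x)$ on a fixed fraction of $B(x,C\tau)$, and hence on all of this ball. So $v_\tau\to w$ a.e.\ on $A$.

By the maximal theorem, $v_\tau$ is bounded in $H^2(B_2)$ modulo affine functions. The convergence on $A$ bounds the affine parts. Any weak limit $v$ equals $w$ a.e.\ on $A$ and satisfies both estimates.
\end{proof}

\section{Proof of the normalized energy decay}\label{sec5}

\subsection{Rescaling and compactness}
Consider balls $B(x_k,r_k)$ and numbers $\eps_k$ such that
\begin{equation}\label{seq}
\eps_k\to0,\qquad r_k^{1/10}=o(\eps_k),\qquad r_k^{1-n}\B(u;B(x_k,r_k))\le\eps_k.
\end{equation}
Put $\rho_k:=r_k/300$ and $u_k(y):=\rho_k^{-3/2}u(x_k+\rho_kR_ky)$, where $R_k$ is a rotation. Define $g_k$ from $g$ in the same way. Then $u_k$ is a local minimizer in $B_{300}$ of
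$$\F_k(w;A):=\B_k(w;A)+\sigma_w(A),\qquad\B_k(w;A):=\int_A\big(|\nabla^2w|^2+\rho_k^4|w-g_k|^2\big),$$
and $\F_k(u_k;\cdot)$ is the rescaled energy of $u$ divided by $\rho_k^{n-1}$. Note that $\rho_k^4\|g_k\|_\infty^2=O(r_k)=o(\eps_k)$. We write $K_k$ and $\K_k$ for the rescalings of $K$ and $\K$.

In this section and the next, $C$ depends only on $n,\alpha,\beta$. The symbols $O$ and $o$ refer to $k\to\infty$ and may depend on all fixed data. We pass to subsequences without relabelling.

Let $D_k$ be sides with $\chi_{D_k}\to\chi_H$ in $L^1(B_2)$, where $H\in\{\R^n,H^+,H^-\}$, and assume that $\HH(K_k\cap D_k\cap B_{200})\le C\eps_k$. Let $\bar v_k$ be the extension of $u_k$ given by Lemma~\ref{ext}. Then
\begin{equation}\label{smallwall}
|\{u_k\ne\bar v_k\}\cap D_k\cap B_2|=o(\eps_k).
\end{equation}
By Poincar\'e's inequality there are affine functions $\ell_k$ such that $v_k:=\eps_k^{-1/2}(\bar v_k-\ell_k)$ satisfies $\|v_k\|_{H^2(B_2)}\le C$. We may assume that $v_k\rightharpoonup v$ in $H^2(B_2)$.

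On $A_k:=\{u_k=\bar v_k\}\cap D_k\cap B_2$, the $L^2$ norm of $\eps_k^{-1/2}\rho_k^2\ell_k$ is at most $C$, by \eqref{seq}. Since $|A_k|\ge1/C$, these affine functions converge to an affine function $p$ with $|p|\le C$ on $B_2$. Define
$$\E(z;A):=\int_{A\cap H}\big(|\nabla^2z|^2+p^2\big)\,dx.$$

\begin{lemma}\label{bulk}
Along a subsequence the following hold.
\begin{enumerate}
\item[(a)] For every open $A\subset B_2$, $\liminf\eps_k^{-1}\B_k(u_k;A\cap D_k)\ge\E(v;A)$.
\item[(b)] For all but countably many $s\in(\frac12,1)$ the following is true. Let $z\in H^2(B_2)$ be such that $z-v$ has compact support in $Q_s$, and let $\iota>0$. For every $s'<s$ close enough to $s$, there are $z_k\in H^2(B_2)$ with $z_k=\bar v_k$ outside $Q_{s'}$ and $\|z_k-\ell_k\|_{H^2}=O(\eps_k^{1/2})$, such that
$$\limsup\eps_k^{-1}\B_k(z_k;F_k\cap Q_s)\le\E(z;Q_s)+\iota$$
whenever $\chi_{F_k}\to\chi_H$ in $L^1(Q_s)$.
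\end{enumerate}
\end{lemma}

\begin{proof}
On $A_k$ we have $\nabla^2u_k=\eps_k^{1/2}\nabla^2v_k$. Moreover $\chi_{A_k}\nabla^2v_k\rightharpoonup\chi_H\nabla^2v$ and $\chi_{A_k}\eps_k^{-1/2}\rho_k^2(u_k-g_k)\to\chi_Hp$ in $L^2(B_2)$. This gives (a).

Let $\lambda$ be a weak* limit of $|\nabla^2v_k|^2dx$, and take $s$ with $\lambda(\partial Q_s)=0$. Choose $s''<s$ such that $z=v$ outside $Q_{s''}$ and $\lambda(\overline Q_s\setminus Q_{s''})<\iota$. For $s'\in(s'',s)$ take a cut-off $\chi\in\mathcal C_c^\infty(Q_{s'};[0,1])$ equal to $1$ on $Q_{s''}$. Set
$$z_k:=\ell_k+\eps_k^{1/2}\big(\chi z+(1-\chi)v_k\big).$$
Since $v_k\to v$ in $H^1$ and $z=v$ where $\chi\neq1$,
$$\eps_k^{-1/2}\nabla^2z_k=\chi\nabla^2z+(1-\chi)\nabla^2v_k+o(1)\qquad\text{in }L^2.$$
Also $\eps_k^{-1/2}\rho_k^2(z_k-g_k)\to p$ in $L^2$. Now (b) follows from the convexity of the square.
\end{proof}

\subsection{Proof of Proposition~\ref{dec1}}
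Suppose that the statement fails for some $\theta$, with $C_*$ to be chosen. Then there are balls satisfying \eqref{seq} with $\eps_k:=\omega(x_k,r_k)$ and $\omega(x_k,\theta r_k)>C_*\theta\eps_k$. Take $D_k=H=\R^n$. Let $m$ be a weak* limit of the measures $\eps_k^{-1}\F_k(u_k;\cdot)$. By Lemma~\ref{bulk}(a), $m\ge\E(v;\cdot)$ in $B_2$.

Take $s,z,\iota,s',z_k$ as in Lemma~\ref{bulk}(b). By \eqref{smallwall} and \eqref{fubini}, there are radii $s_k\in(s',s)$ for which \eqref{wall} holds with $w=z_k$ and the wall has measure $o(\eps_k)$. Hence $m(Q_{s'})\le\E(z;Q_s)+\iota$. Letting $s'\to s$ and $\iota\to0$, we get
$$\E(v;Q_s)\le m(Q_s)\le\E(z;Q_s).$$
The choice $z=v$ shows that $m=\E(v;\cdot)$ in $Q_s$. The other choices show that $v$ is biharmonic in $Q_s$. Thus $m(\overline B_t)\le Ct^n$ for $t\le1/4$. With $t=300\theta$ this gives $\limsup\eps_k^{-1}\omega(x_k,\theta r_k)\le C\theta$, a contradiction if $C_*>C$. \qed

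\section{Proof of the excess decay}\label{sec6}

Let $x_k\in\K$ and $X(x_k,r_k)\le\eps_k$, where $\eps_k\to0$ and $r_k^{1/10}=o(\eps_k)$. We rescale as in Section~\ref{sec5}, with $R_ke_n=\nu(x_k,r_k)$. Let $I_k$ be the rescaling of $I_{r_k}$. Then
\begin{equation}\label{exc}
\B_k(u_k;B_{300})+\HH(B_{300}\cap K_k\setminus I_k)+\int_{B_{300}\cap I_k}|\nu_K-e_n|^2\,d\HH\le C\eps_k.
\end{equation}

\subsection{The two phases}
Put $\psi^\pm:=\min\{|Z-P^\pm|,d\}$. By \eqref{chain}, \eqref{upper} and the Cauchy--Schwarz inequality,
$$\int_{B(x_k,r_k)}|\nabla\psi^\pm|\,dx=O(r_k^{n-1/2}).$$
The interval $(d_{r_k},d_{r_k/2})$ has length comparable to $r_k^{1/4}$. By the coarea formula it contains a level $t_k$ such that the rescalings $E_k^\pm$ of the sets $\{\psi^\pm<t_k\}$ have finite perimeter in $B_{300}$ and
\begin{equation}\label{holes}
\HH(B_{300}\cap\partial^*E_k^\pm\setminus K_k)=O(r_k^{1/4}).
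\end{equation}
The sets $E_k^\pm$ are disjoint. Moreover $I_k\subset\partial^*E_k^\pm$, with inner normals $\pm\nu_K$.

\begin{proof}[Proof of Lemma~\ref{flat}]
We may choose $\eps_k$ as above. By \eqref{upper}, we may assume that $\HH\llcorner K_k\rightharpoonup\lambda$ and $\chi_{E_k^\pm}\to\chi_{E^\pm}$ in $B_{300}$. By \eqref{exc} and \eqref{holes}, $D\chi_{E^\pm}=\pm e_n\lambda$. So $\chi_{E^+}$ is a nondecreasing function of $x_n$.

Let $y\in B_{300}$ be a limit of points of $\K_k$. The bulk energy tends to zero, so \eqref{lower} shows that $y$ lies in the support of $\lambda$. This applies in particular to $y=0$. Hence $E^\pm=H^\pm$ and $\lambda=\HH\llcorner\{x_n=0\}$, and every such $y$ has $y_n=0$.
\end{proof}

Set $V:=B'_{200}\times(-1,1)$. For large $k$ the region $V\cap\{x_n>1/4\}$ misses $K_k$. There $E_k^+$ has perimeter $O(r_k^{1/4})$, and the measure of its complement tends to zero. By the relative isoperimetric inequality, that measure is $O(r_k^{1/4})$. The same holds for $E_k^-$ below. Slicing vertically, we find that for all $x'\in B'_{200}$ outside a set of measure $O(r_k^{1/4})$,
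\begin{equation}\label{ends}
\{x'\}\times(\tfrac14,1)\subset E_k^+\quad\text{and}\quad\{x'\}\times(-1,-\tfrac14)\subset E_k^-
\end{equation}
up to sets of zero length.

\medskip\noindent{\bf The calibration.} Let $\phi_k:=\frac12(\chi_{E_k^+}-\chi_{E_k^-})$, and write $D\phi_k\llcorner K_k=\mathbf n_k\,\HH\llcorner K_k$. Then $|\mathbf n_k|\in\{0,\frac12,1\}$, and $\mathbf n_k=\nu_K$ on $I_k$. For a unit vector $\nu$ define
$$\mu_{k,\nu}:=\sigma_{u_k}-\kappa\,(\nu\cdot\mathbf n_k)\,\HH\llcorner K_k.$$
Its density with respect to $\HH\llcorner K_k$ is at most $2\alpha$, and there are three possibilities.
\begin{itemize}
\item If $|\mathbf n_k|\le\frac12$, the density is at least $\beta-\kappa/2>0$. This is the only use of $\alpha<2\beta$.
\item In the crease case, at a point of the crack, the density is at least $\alpha-\beta>0$.
\item At every other point the traces lie in $\overline B(P^\pm,t_k)$. So the point belongs to the rescaling of $I_{r_k/2}$, $\mathbf n_k=\nu_K$, and the density is $\frac\kappa2|\nu_K-\nu|^2$.
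\end{itemize}
Denoting the rescaled measures $\mathsf s_{r,\nu}$ by the same symbol, we conclude that
\begin{equation}\label{equiv}
C^{-1}\mathsf s_{r_k/2,\nu}\le\mu_{k,\nu}\le C\,\mathsf s_{r_k,\nu}.
\end{equation}
By \eqref{ends}, $D_n\phi_k(Q_s)=|B'_s|+O(r_k^{1/4})$, uniformly for $s\in(\frac12,1)$. With \eqref{holes} this gives
\begin{equation}\label{flux}
\mu_{k,e_n}(Q_s)=\sigma_{u_k}(Q_s)-\kappa|B'_s|+o(\eps_k).
\end{equation}

\subsection{Lipschitz approximation}

\begin{lemma}\label{lip}
For large $k$ there are a $1$-Lipschitz function $f_k$ on $\R^{n-1}$, with $\|f_k\|_\infty\to0$, and a Borel set $G_k\subset B'_{200}$ such that
$$|B'_{200}\setminus G_k|+\int_{B'_{200}}|\nabla f_k|^2+\HH\big(K_k\cap V\setminus{\rm graph}(f_k|_{G_k})\big)\le C\eps_k.$$
For $x'\in G_k$, the segment $\{x'\}\times(-1,1)$ meets $K_k$ only at $(x',f_k(x'))$. This point lies in $I_k$, and there $\nu_K=(-\nabla f_k,1)/\sqrt{1+|\nabla f_k|^2}$.
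\end{lemma}

\begin{proof}
Let $L\le1/2$ be a small dimensional constant, and put
$$N:=\{y\in I_k\cap V:|\nu_K-e_n|\le L\},\qquad Y:=(K_k\cup\partial^*E_k^+)\cap V\setminus N.$$
By \eqref{exc} and \eqref{holes}, $\HH(Y)\le C\eps_k$. Let $\lambda$ be the projection of $\HH\llcorner Y$ onto $B'_{200}$.

On almost every vertical segment, $\chi_{E_k^+}$ jumps upwards at each point of $N$ and does not jump outside $N\cup Y$. So the numbers of such points above $x'$ satisfy $\#N_{x'}\le1+\#Y_{x'}$.

Define $h(x'):=1-\int_{-1}^1\chi_{E_k^+}(x',t)\,dt$. On $N$, the horizontal part of the normal is at most $2L$ times its vertical part. By the area formula, for every Borel set $A'$,
$$|Dh|(A')\le2L\int_{A'}\#N_{x'}\,dx'+\lambda(A')\le2L|A'|+2\lambda(A').$$

Let $G_k$ be the set of Lebesgue points $x'$ of $h$ such that \eqref{ends} holds, $\#Y_{x'}=0$, and the maximal function of $\lambda$ at $x'$ is at most $L$. By the weak type inequality, $|B'_{200}\setminus G_k|\le C\eps_k$. After discarding a null set, the segment above each $x'\in G_k$ contains exactly one point of $N$, at height $h(x')$.

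The maximal function of $|Dh|$ is at most $CL$ on $G_k$. By the usual pointwise estimate for $BV$ functions, $h$ is $1$-Lipschitz on $G_k$ if $L$ is small. By Lemma~\ref{flat}, $\sup_{G_k}|h|\to0$. Let $f_k$ be a $1$-Lipschitz extension of $h|_{G_k}$ with the same supremum norm.

The formula for $\nu_K$ holds a.e.\ on $G_k$, and we discard the exceptional set. Then \eqref{exc} gives $\int_{G_k}|\nabla f_k|^2\le C\eps_k$, while $|\nabla f_k|\le1$ elsewhere. Finally, the part of $N$ above $B'_{200}\setminus G_k$ has measure at most $2\int_{B'_{200}\setminus G_k}(1+\#Y_{x'})\,dx'\le C\eps_k$.
\end{proof}

Since $K_k\cap B_{200}\subset V$ for large $k$, Section~\ref{sec5} applies to both sides $D_k^\pm:=\{\pm(x_n-f_k)>0\}$, with $H=H^\pm$. We obtain $\bar v_k^\pm$, $\ell_k^\pm$, $v^\pm$ and $\E^\pm$. Let $c_k$ be the mean of $f_k$ on $B'_1$. We may assume that
$$\hat f_k:=\eps_k^{-1/2}(f_k-c_k)\rightharpoonup f\quad\text{in }H^1(B'_1),\qquad\|f\|_{H^1}\le C.$$
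By \eqref{exc} and \eqref{equiv} we may also assume that
$$m_k:=\eps_k^{-1}\big(\B_k(u_k;\cdot)+\mu_{k,e_n}\big)\rightharpoonup m .$$
On the graph above $G_k$, the measure $\mu_{k,e_n}$ equals $\kappa(\sqrt{1+|\nabla f_k|^2}-1)\,dx'$. We have $\nabla f_k\to0$ and $\chi_{G_k}\to1$ in measure, so weak lower semicontinuity and Lemma~\ref{bulk}(a) give
\begin{equation}\label{mlower}
m\ge m_0:=\E^+(v^+;\cdot)+\E^-(v^-;\cdot)+\tfrac\kappa2|\nabla f|^2\,\HH\llcorner\{x_n=0\}\qquad\text{in }Q_1.
\end{equation}

\subsection{The position of a crease}

\begin{lemma}\label{slave}
In the crease case, $\ell_k^+-\ell_k^-=j_k(x_n-a_k(x'))$, where $a_k$ is affine and
$$|j_k|^{-1}=O(r_k^{1/2}),\qquad\int_{B'_1}|f_k-a_k|=o(\eps_k).$$
Consequently $f$ is affine and $\eps_k^{-1/2}\nabla a_k\to\nabla f$.
\end{lemma}

\begin{proof}
On $E_k^\pm$ we have $|\rho_k^{1/2}R_k\nabla u_k-P_1^\pm|<d$. On most of $B_2\cap H^\pm$, the vector $\nabla u_k$ is within $1$ of $\nabla\ell_k^\pm$. Since $|P_1^+-P_1^-|=4d$, it follows that $J_k:=|\nabla\ell_k^+-\nabla\ell_k^-|\ge d\rho_k^{-1/2}$ for large $k$.

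By \eqref{smallwall}, for all $x'\in G_k\cap B'_1$ outside a set of measure $o(\eps_k)$, the function $u_k-\bar v_k^+$ vanishes on a subset of $\{x'\}\times(\frac12,1)$ of positive length. It is of class $W^{2,1}$ on $\{x'\}\times(f_k(x'),1)$, and it vanishes together with its derivative at some point. So it is bounded on this segment by $C\int_{-1}^1(|\nabla^2u_k|+|\nabla^2\bar v_k^+|)\,dx_n$. Moreover, $|\bar v_k^+-\ell_k^+|$ is bounded on the segment by a constant times its $W^{1,1}$ norm along $\{x'\}\times(-1,1)$.

The same holds below the graph. At $(x',f_k(x'))$ the function $u_k$ is continuous along the segment, because $I_k\subset K_1(u_k)$. For these $x'$ we therefore get
$$|(\ell_k^+-\ell_k^-)(x',f_k(x'))|\le q_k(x'),\qquad\|q_k\|_{L^2(B'_1)}\le C\eps_k^{1/2}\le1.$$

The function $y_k(x'):=J_k^{-1}(\ell_k^+-\ell_k^-)(x',f_k(x'))$ is $2$-Lipschitz. By Chebyshev's inequality, $|y_k|\le J_k^{-1/2}$ outside a subset of $B'_1$ of measure at most $C\eps_k+J_k^{-1}\le C\eps_k$. Hence $|y_k|\le J_k^{-1/2}+C\eps_k^{1/(n-1)}$ on all of $B'_1$, and
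$$\int_{B'_1}|y_k|\le CJ_k^{-1/2}+C\eps_k^{\frac n{n-1}}=o(\eps_k).$$
Since $y_k\to0$ and $f_k\to0$ uniformly, the horizontal part of $J_k^{-1}\nabla(\ell_k^+-\ell_k^-)$ tends to zero. So $\ell_k^+-\ell_k^-$ has the stated form, with $|j_k|\ge J_k/2$ and $|f_k-a_k|\le2|y_k|$. Finally, $\eps_k^{-1/2}(a_k-c_k)\to f$ in $L^1(B'_1)$.
\end{proof}

\subsection{Construction of the competitors}

\begin{lemma}\label{comp}
For all but countably many $s\in(\frac12,1)$ the following holds. Let $z^\pm\in H^2(B_2)$ and $\zeta\in H^1(B'_1)$ be such that $z^\pm-v^\pm$ and $\zeta-f$ have compact support in $Q_s$ and $B'_s$ respectively. In the crease case assume that $\zeta=f$. Then
$$m(Q_s)\le\E^+(z^+;Q_s)+\E^-(z^-;Q_s)+\frac\kappa2\int_{B'_s}|\nabla\zeta|^2.$$
\end{lemma}

\begin{proof}
Fix $\iota>0$, and take $s'\in(\frac12,s)$ close to $s$ and $z_k^\pm$ as in Lemma~\ref{bulk}(b). In each case we choose a set $F_k$ converging to $H^+$ and put
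$$w_k:=z_k^+\chi_{F_k}+z_k^-(1-\chi_{F_k}).$$
The singular set of $w_k$ is contained in $\partial^*F_k$.

\medskip\noindent{\bf Step 1: The crack case.} Interpolate between $\zeta$ and $\hat f_k$ exactly as in the proof of Lemma~\ref{bulk}(b). This gives functions $\zeta_k$, bounded in $H^1$ and equal to $\hat f_k$ outside $B'_{s'}$, with
$$\limsup\int_{B'_s}|\nabla\zeta_k|^2\le\int_{B'_s}|\nabla\zeta|^2+\iota.$$
Let $\tilde f_k$ be the truncation of $c_k+\eps_k^{1/2}\zeta_k$ to $[-\frac14,\frac14]$, and let $F_k:=\{x_n>\tilde f_k\}$. In $Q_s\setminus Q_{s'}$ we have $F_k=D_k^+$. So \eqref{smallwall} and \eqref{fubini} provide $s_k\in(s',s)$ for which \eqref{wall} holds with a wall of measure $o(\eps_k)$. Since $\sqrt{1+t^2}\le1+t^2/2$,
\begin{equation}\label{surf}
\sigma_{w_k}(Q_{s_k})\le\kappa|B'_{s_k}|+\eps_k\Big(\frac\kappa2\int_{B'_s}|\nabla\zeta|^2+C\iota\Big)+o(\eps_k).
\end{equation}

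\medskip\noindent{\bf Step 2: The crease case.} By Lemma~\ref{slave},
$$\Psi_k:=\frac{z_k^+-z_k^-}{j_k}=x_n-a_k(x')+b_k,\qquad\|b_k\|_{H^2(Q_1)}\le|j_k|^{-1}.$$
Let $N_k$ be the upward unit normal of the graph of $a_k$. Distinguishing the cases $|\nabla b_k|\le\frac12$ and $|\nabla b_k|>\frac12$, we see that
$$0\le|\nabla\Psi_k|-N_k\cdot\nabla\Psi_k\le C|\nabla b_k|^2.$$
By the coarea formula there is $h_k\in(0,r_k^{1/4}/|j_k|)$ such that $F_k:=\{\Psi_k>-h_k\}$ has finite perimeter in $Q_1$ and
\begin{equation}\label{calib}
\big(|D\chi_{F_k}|-N_k\cdot D\chi_{F_k}\big)(Q_1)\le\frac C{|j_k|\,r_k^{1/4}}=O(r_k^{1/4}).
\end{equation}

At a point of $\Delta_k:=Q_1\cap(F_k\triangle\{x_n>a_k\})$, either $|b_k|>|j_k|^{-1/2}$ or $|x_n-a_k|\le2|j_k|^{-1/2}$. Hence $|\Delta_k|=O(r_k^{1/4})$. Together with Lemma~\ref{slave} and \eqref{smallwall}, this gives
$$|\{w_k\ne u_k\}\cap Q_s\setminus Q_{s'}|=o(\eps_k).$$

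Put $\tau_k:=r_k^{1/10}$. By \eqref{fubini} we can choose $s_k\in(s',s)$ with two properties. First, \eqref{wall} holds with a wall of measure $o(\eps_k)$. Second, for both $\varrho=s_k$ and $\varrho=s_k-\tau_k$, the trace of $\Delta_k$ on $\partial Q_\varrho$ has measure $O(r_k^{1/4})$. For these two radii, the divergence theorem and \eqref{calib} give
\begin{equation}\label{per}
\HH(\partial^*F_k\cap Q_\varrho)=|B'_\varrho|\sqrt{1+|\nabla a_k|^2}+O(r_k^{1/4}).
\end{equation}

Take $\chi_k\in\mathcal C_c^\infty(Q_{s_k})$ equal to $1$ on $Q_{s_k-\tau_k}$, with $\|\chi_k\|_{\mathcal C^2}\le C\tau_k^{-2}$. In the definition of $w_k$, replace $z_k^+$ by $z_k^++j_kh_k\chi_k$. This leaves the wall unchanged. The squared $H^2$ norm of the correction is at most $Cr_k^{1/2}\tau_k^{-4}=Cr_k^{1/10}=o(\eps_k)$, so the bound of Lemma~\ref{bulk}(b) persists.

At $\HH$-a.e.\ point of $\partial^*F_k$ the approximate limit of $\Psi_k$ is $-h_k$. Hence the two traces of the new $w_k$ agree on $\partial^*F_k\cap Q_{s_k-\tau_k}$, and this part of the interface costs at most $\beta$ per unit area. By \eqref{per}, the rest of $\partial^*F_k\cap Q_{s_k}$ has measure $O(\tau_k)=o(\eps_k)$. Since $\eps_k^{-1/2}\nabla a_k\to\nabla f$, estimate \eqref{surf} holds again.

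\medskip\noindent{\bf Step 3: Comparison.} In both cases, subtract $\kappa|B'_{s_k}|$ from both sides of \eqref{wall} and divide by $\eps_k$. By \eqref{flux}, the left-hand side becomes $m_k(Q_{s_k})+o(1)$. By \eqref{surf} and Lemma~\ref{bulk}(b),
$$m(Q_{s'})\le\E^+(z^+;Q_s)+\E^-(z^-;Q_s)+\frac\kappa2\int_{B'_s}|\nabla\zeta|^2+C\iota.$$
We conclude by letting $s'\to s$ and $\iota\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{dec2}}
Suppose that the statement fails for some $\theta$, with $C_*$ to be chosen. We obtain a sequence as above with $\eps_k=X(x_k,r_k)$ and $X(x_k,\theta r_k)>C_*\theta\eps_k$.

Lemma~\ref{comp} with $z^\pm=v^\pm$ and $\zeta=f$, together with \eqref{mlower}, shows that $m=m_0$ in $Q_s$ for some $s>\frac12$. The other competitors then show that $v^\pm$ satisfy the hypothesis of Lemma~\ref{plate}. They also show that $f$ is harmonic in $B'_s$ in the crack case. In the crease case $f$ is affine. With $t:=300\theta$ and $\xi:=\nabla f(0)$, we obtain
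\begin{equation}\label{limitdecay}
m(\overline Q_t)\le Ct^n+\frac\kappa2\int_{B'_t}|\nabla f|^2,\qquad\int_{B'_t}|\nabla f-\xi|^2\le Ct^{n+1}.
\end{equation}

We now tilt the reference direction. Let $\nu_k:=(-\eps_k^{1/2}\xi,1)/\sqrt{1+\eps_k|\xi|^2}$, so that
$$e_n-\nu_k=\big(\eps_k^{1/2}\xi,\tfrac12\eps_k|\xi|^2\big)+O(\eps_k^{3/2}).$$
By Lemma~\ref{lip},
$$\int_{K_k\cap Q_t}\mathbf n_k\,d\HH=\int_{B'_t}(-\nabla f_k,1)\,dx'+O(\eps_k).$$
Therefore
$$\eps_k^{-1}\big(\mu_{k,\nu_k}-\mu_{k,e_n}\big)(Q_t)\longrightarrow\kappa\int_{B'_t}\big(\tfrac12|\xi|^2-\xi\cdot\nabla f\big)\,dx'.$$
Adding this to \eqref{limitdecay} completes the square:
$$\limsup\eps_k^{-1}\big(\B_k(u_k;Q_t)+\mu_{k,\nu_k}(Q_t)\big)\le Ct^n+\frac\kappa2\int_{B'_t}|\nabla f-\xi|^2\le Ct^n.$$
Since $\theta r_k\le r_k/2$, the first inequality in \eqref{equiv} gives $\limsup\eps_k^{-1}X(x_k,\theta r_k)\le C\theta$. This is a contradiction if $C_*>C$. \qed

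\section{Appendix}

The first lemma is a second order Poincar\'e inequality for functions with a small singular set.

\begin{lemma}\label{poinc}
For each $\eta>0$ there are $\delta,C>0$, depending only on $n$ and $\eta$, with the following property. Let $\Gamma=\Gamma(x,T)$ and $w\in\A(\Gamma)$, with $\HH(K(w)\cap\Gamma)\le\delta T^{n-1}$. Then there is an affine function $\ell$ such that
$$|w-\ell|+T|\nabla w-\nabla\ell|\le CT^{2-n}\int_\Gamma|\nabla^2w|$$
outside a subset of $\Gamma$ of measure at most $\eta T^n$.
\end{lemma}

\begin{proof}
We may assume that $T=1$. The set $\Gamma$ is convex. Integrating first over pairs $(y,z)$ with $z-y$ fixed, we obtain
$$\int_\Gamma\int_\Gamma\#\big(K(w)\cap[y,z]\big)\,dz\,dy\le C\delta,$$
$$\int_\Gamma\int_\Gamma\Big(\int_{[y,z]}|\nabla^2w|\,d\HH^1\Big)dz\,dy\le C\int_\Gamma|\nabla^2w|.$$
Choose $y$ such that the two integrals in $z$ satisfy the same bounds, up to a dimensional factor, and such that slicing applies to $[y,z]$ for a.e.\ $z$.

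If $\delta$ is small, then for all $z$ outside a set of measure $\eta$ the segment $[y,z]$ misses $K(w)$, and $\int_{[y,z]}|\nabla^2w|\le C\eta^{-1}\int_\Gamma|\nabla^2w|$. Taylor's formula gives the claim with $\ell(z):=w(y)+\nabla w(y)\cdot(z-y)$.
\end{proof}

The second lemma is the classical boundary estimate for a plate with a free edge.

\begin{lemma}\label{plate}
Let $H=H^\pm$ and $v\in H^2(Q_{1/2})$. Suppose that $\int_H\nabla^2v:\nabla^2\varphi=0$ for all $\varphi\in\mathcal C_c^\infty(Q_{1/2})$. Then $|\nabla^2v|\le C\|v\|_{H^2}$ on $Q_{1/4}\cap H$.
\end{lemma}

\begin{proof}
Testing with $\chi^4v$, for a cut-off $\chi$, bounds the $H^2$ norm of $v$ on a smaller half-cylinder by its $H^1$ norm on a larger one. Apply this repeatedly to horizontal difference quotients. All horizontal derivatives of $\nabla^2v$ are then bounded in $L^2$ on $Q_{1/3}\cap H$.

The equation $\Delta^2v=0$ gives the same bounds for $\partial_n^4v$. Interpolation on vertical segments gives them for $\partial_n^3v$. The Sobolev embeddings in $x'$ and in $x_n$ conclude the proof.
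\end{proof}

We end with the strong formulation of \cite{CLT2}. A triple $(L_0,L_1,w)$ is \emph{admissible} if $L_0,L_1\subset\Omega$ are Borel sets, $L:=L_0\cup L_1$ is relatively closed, $w\in\mathcal C^2(\Omega\setminus L)$, and $w$ is approximately continuous on $\Omega\setminus L_0$. Its energy is
$$\int_{\Omega\setminus L}\big(|\nabla^2w|^2+|w-g|^2\big)\,dx+\alpha\HH(L_0)+\beta\HH(L_1\setminus L_0).$$

\begin{corollary}\label{strong}
For all $n\ge2$, $0<\beta\le\alpha\le2\beta$ and $g\in L^\infty(\Omega)$, this energy attains its minimum among admissible triples.
\end{corollary}

\begin{proof}
Consider an admissible triple of finite energy. On a segment $J\subset\Omega\setminus L$, either $w$ is monotone or its derivative along $J$ vanishes somewhere. So its truncation at level $M$ has variation at most $2M+\HH^1(J)\int_J|\nabla^2w|$ on $J$. Since $\HH(L)<\infty$, integration over lines shows that the truncations of $w$ have locally integrable gradient in $\Omega$. The same is clearly true for the truncations of $\partial_iw$.

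By \cite[Proposition 4.4]{AFP}, all these truncations belong to $SBV_{\rm loc}(\Omega)$. Thus $w\in\A(\Omega)$, with $K(w)\subset L$ and $K_0(w)\subset L_0$. As $\alpha\ge\beta$, the energy of the triple is at least $\F(w;\Omega)$.

Now let $u$ minimize $\F$ in $\A(\Omega)$. Let $L_0$ be the set of points of $\K$ where $u$ has no finite approximate limit, and let $L_1:=\K\setminus L_0$. By Corollary~\ref{closed} and the first assertion of Proposition~\ref{init}, the precise representative of $u$ gives an admissible triple with energy $\F(u;\Omega)$.
\end{proof}

\end{document}
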